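\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}
\numberwithin{equation}{section}

\begin{document}

\title[On the number of discrete series representations]{On the number of discrete series representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the discrete series representations of an absolutely almost simple group over a finite extension of $\Q_p$, ordered by formal degree. The number with formal degree at most $X$ has order $X^{2/h}$, where $h$ is the Coxeter number. We determine the main term exactly, as a sum over elliptic maximal tori, and we obtain a power saving in the error. There is no condition on $p$, and both the group and its tori may be \textit{wildly ramified}. This extends a theorem of Larsen and Lubotzky from anisotropic groups to all such groups, and sharpens it to an asymptotic formula.
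\end{abstract}

\maketitle

\section{Introduction}

Weyl's dimension formula turns the enumeration of the irreducible representations of a compact Lie group into a lattice point problem. The outcome is usually encoded in the series $\sum_\pi (\dim \pi)^{-s}$, known as the Witten zeta function \cite{Wit}. The same series makes sense for anisotropic semisimple $p$-adic groups. Although their representations look entirely different, they turn out to grow at the same rate.

\begin{thm}[Larsen--Lubotzky]\label{thm:LL}
\textup{\cite[Theorems 5.1 and 7.1]{LaLu}} \\
Let $G$ be a simply connected compact simple Lie group, or the group $SL_1(D)$ for a central division algebra $D \neq F$ over a finite extension $F$ of $\Q_p$. Let $h$ be the Coxeter number of its absolute root system. Then $\sum_{\pi \in \mathrm{Irr}(G)} (\dim \pi)^{-s}$ has abscissa of convergence $2/h$.
\end{thm}

For a noncompact semisimple group, the natural substitutes for irreducible representations and their dimensions are the discrete series representations $\pi$ and their formal degrees $d(\pi)$. Thus one would like to know the behaviour of
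\[
N_G(X) := \# \{ \pi \text{ in the discrete series of } G : d(\pi) \leq X \} .
\]
For real groups, Harish-Chandra's classification leads back to the lattice point problem. For $p$-adic groups much less is available. The formal degrees for inner forms of $GL_n$ were computed in \cite{CMS,SiZi}. When $G$ is tamely ramified and $p$ does not divide the order of the Weyl group, all supercuspidal representations come from Yu's construction \cite{Yu,Fin}, and their formal degrees are known \cite{Sch}. Recently, tame supercuspidal representations \cite{FiSc} and types \cite{Nie} have been constructed without restrictions on $p$. Still, we are not aware of any determination in the literature of the order of growth of $N_G$ outside type $A$. In this paper we find its asymptotic behaviour in all types and for all $p$.

Let $F$ be a finite extension of $\Q_p$ with residue field of cardinality $q$. Let $\mc G$ be a connected, absolutely almost simple $F$-group, of absolute rank $\ell$ and with Coxeter number $h$. We write $G = \mc G(F)$ and $\mf g = \mathrm{Lie}(G)$. Fix a character $\psi$ of $F$ which is trivial on $\mf o_F$ but not on any larger fractional ideal, and let $\langle \, , \rangle$ be the Killing form. We endow $\mf g$ and every Cartan subalgebra $\mf t$ with the Haar measure that is self-dual for $\psi \circ \langle \, , \rangle$. Via the exponential map near $0$, this normalizes the Haar measures on $G$ and on its maximal tori $T$. For $Y \in \mf t$ we put $D(Y) = \det (\ad Y \,|\, \mf g / \mf t)$. Our main term is
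\begin{equation}\label{eq:V}
V_G (X) := \sum_T \frac{\vol (T)}{|W_T|} \, \vol \big\{ Y \in \mf t : |D(Y)|^{1/2} \leq X \vol (T) \big\} .
\end{equation}
Here $T$ runs through the finitely many $G$-conjugacy classes of elliptic maximal tori, and $W_T$ is the quotient by $T$ of the normalizer of $T$ in $G$.

\begin{thm}[see Theorem \ref{thm:main}]\label{intro:main} \ \\
Put $\theta = \frac{2 (\ell - 1)}{h (\ell - 1) + 1}$, so that $\theta < 2/h$. For $X \geq 2$ we have
\[
N_G (X) = V_G (X) + O \big( X^\theta (\log X)^{\ell - 1} \big) ,
\]
and $X^{-2/h} V_G (X)$ is a periodic function of $\log X$ which lies between two positive constants. The series $\sum_\pi d(\pi)^{-s}$ has abscissa of convergence $2/h$. It extends meromorphically to $\mathrm{Re}(s) > \theta$, with a simple pole at $s = 2/h$.
\end{thm}

Every elliptic torus, however wildly ramified, contributes a positive proportion of \eqref{eq:V}. We produce the corresponding supercuspidal representations from very regular elements of $\mf t$, following ideas that go back to G\'erardin \cite{Ger} and Howe \cite{How} (see also \cite{Adl}). The real issue is to show that there are few other discrete series representations, without classifying them. For that we compare formal degrees with honest dimensions.

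\begin{prop}[see Proposition \ref{prop:degree}]\label{intro:degree} \ \\
Let $K \subset G$ be a sufficiently small open pro-$p$ subgroup, and let $\mu_K (\pi)$ be the least dimension of an irreducible constituent of $\pi |_K$. There is an integer $n_K$ such that
\[
n_K^{-1} \mu_K (\pi) \leq \vol (K) \, d(\pi) \leq \mu_K (\pi)
\]
for every discrete series representation $\pi$ of $G$.
\end{prop}

This refines the integrality of formal degrees \cite{Vig,ScSt,Mey}, and it is deduced from the same Euler--Poincar\'e formula. Next we show that a constituent of nearly minimal dimension can be chosen with Kirillov orbit close to one of finitely many Cartan subalgebras. That gives a version of Weyl's dimension formula, up to bounded factors.

\begin{prop}[see Proposition \ref{prop:param}]\label{intro:param} \ \\
There is a map $\pi \mapsto Y_\pi$ from the discrete series of $G$ to a finite union of Cartan subalgebras, such that the quotient of $d(\pi)$ by $\prod_\alpha \max (1, |\alpha (Y_\pi)|)^{1/2}$ lies between two positive constants. Here $\alpha$ runs over all absolute roots. For any lattice in $\mf g$, the number of $\pi$ with $Y_\pi$ in a given coset is bounded independently of the coset.
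\end{prop}

Proposition \ref{intro:degree} also holds over local function fields. The other results rely on the exponential map, and we prove them only in characteristic zero.

\section{Formal degrees and pro-$p$ subgroups}

In this section $G$ may be any connected semisimple group over a non-archimedean local field. All representations are smooth and complex. Fix a chamber in the Bruhat--Tits building of $G$, and a set $\mc F$ of faces of this chamber that represents the $G$-orbits of facets. The stabilizer $G_{\mf f}$ of $\mf f \in \mc F$ is compact and open. Schneider and Stuhler defined open normal subgroups $U_{\mf f}^{(e)} \subset G_{\mf f}$ for $e \in \Z_{\geq 0}$. For every discrete series representation $\pi$ and all sufficiently large $e$,
\begin{equation}\label{eq:EP}
d(\pi) = \sum\nolimits_{\mf f \in \mc F} (-1)^{\dim \mf f} \vol (G_{\mf f})^{-1} \dim \pi^{U_{\mf f}^{(e)}} .
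\end{equation}
This formula is from \cite[\S III.4]{ScSt}, and it was established in arbitrary characteristic in \cite{Mey}.

\begin{prop}\label{prop:degree}
Let $K$ be an open pro-$p$ subgroup of $\bigcap_{\mf f \in \mc F} G_{\mf f}$, and let $n_K$ be the least common multiple of the indices $[G_{\mf f} : K]$.
\enuma{
\item For $\tau \in \mathrm{Irr}(K)$, the formal degrees of the discrete series representations that contain $\tau$ have sum at most $\dim (\tau) / \vol (K)$.
\item For every discrete series representation $\pi$,
\[
n_K^{-1} \mu_K (\pi) \leq \vol (K) \, d(\pi) \leq \mu_K (\pi).
\]
}
\end{prop}
\begin{proof}
(a) Let $e_\tau \in C_c^\infty (G)$ be the idempotent supported on $K$ that projects onto $\tau$-isotypic components. By the Schur orthogonality relations and Bessel's inequality,
\[
\sum\nolimits_\pi d(\pi) \tr \pi (e_\tau) \leq \| e_\tau \|_{L^2 (G)}^2 = \dim (\tau)^2 / \vol (K) .
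\]
If $\pi$ contains $\tau$, then $\tr \pi (e_\tau) \geq \dim \tau$.

(b) The upper bound follows from part (a). As $K$ is pro-$p$, the dimensions of the irreducible constituents of $\pi |_K$ are powers of $p$. Hence they are all divisible by the smallest one, $\mu_K (\pi)$. The spaces of invariants in \eqref{eq:EP} are $K$-stable, so their dimensions are divisible by $\mu_K (\pi)$ as well. Therefore the positive number $n_K \vol (K) \, d(\pi)$ lies in $\mu_K (\pi) \Z$.
\end{proof}

\section{Semisimple elements attached to representations}

From now on $F$ and $\mc G$ are as in Theorem \ref{intro:main}. We write $A \ll B$ if $A \leq c B$ for a constant $c$ that depends only on $\mc G$, $F$ and fixed auxiliary choices, and $A \asymp B$ if $A \ll B \ll A$. The normalized absolute value of $F$ is extended to an algebraic closure. Lattices are $\mf o_F$-lattices and norms are ultrametric. For $Y \in \mf g$ we put $\psi_Y = \psi (\langle Y, \cdot \rangle)$, and for a lattice $\Lambda \subset \mf g$ we put $\Lambda^\perp = \{ Y \in \mf g : \psi_Y |_\Lambda = 1 \}$. Let $\mf T$ be a set of representatives for the conjugacy classes of maximal tori in $G$. It is finite and it contains an elliptic torus \cite[\S 6.4 and Theorem 6.21]{PlRa}.

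Embed $\mc G$ in some $GL_N$ and take $L_0 = p^m (\mf g \cap M_N (\mf o_F))$, with $m \geq 2$ large. Then $[L_0,L_0] \subset p^2 L_0$, and the exponential series gives a measure-preserving homeomorphism from $L_0$ to a uniform pro-$p$ group $K$ to which Proposition \ref{prop:degree} applies. This series converges on all conjugates of $L_0$ and is $G$-equivariant. We put $L = 2 L_0$. The factor $2$ allows us to state the orbit method for all $p$ at once.

\begin{thm}[Orbit method]\label{thm:orbit}
\textup{\cite{How}, \cite[\S 2]{Jai}, see also \cite{BoSa}} \\
There is a bijection $\Omega \mapsto \tau_\Omega$ from the set of $K$-orbits in $\mf g / L_0^\perp$ to $\mathrm{Irr}(K)$, such that
\[
\tr \tau_\Omega (\exp Z) = |\Omega|^{-1/2} \sum\nolimits_{Y \in \Omega} \psi_Y (Z) \qquad \text{for all } Z \in L .
\]
\end{thm}

We give $\mf g$ the norm with unit ball $L$ and values in $|F|$, and we use the associated operator norms on its exterior powers. By the theory of elementary divisors,
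\[
\delta (Y) := \big[ L + [Y,L] : L \big] = \max\nolimits_{k \geq 0} \| \wedge^k \ad Y \| .
\]
Clearly $\delta (Y + A) = \delta (Y)$ if $[A,L] \subset L$. Multiplication by a fixed nonzero scalar changes $\delta$ by a bounded factor, and so does conjugation by an element of a fixed compact set. It follows that the same holds for translation by an element of a fixed bounded set. We also define
\[
\Delta (Y) := \prod\nolimits_\lambda \max (1, |\lambda|)^{1/2} ,
\]
where $\lambda$ runs over the eigenvalues of $\ad Y$, with multiplicities. For $T \in \mf T$, the algebra $\ad \mf t$ is diagonal in a fixed basis over a splitting field. Hence
\begin{equation}\label{eq:deltat}
\delta (Y) \asymp \Delta (Y)^2 \qquad \text{for } Y \in \mf t .
\end{equation}

For $Z \in L_0$, the operator $(e^{\ad Z} - 1) / \ad Z$ is an automorphism of $L_0^\perp$. Thus $\exp Z$ fixes $Y + L_0^\perp$ if and only if $[Z,Y] \in L_0^\perp$. For the orbit $\Omega$ of $Y + L_0^\perp$ we find
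\begin{equation}\label{eq:dim}
\dim (\tau_\Omega)^2 = |\Omega| = \big[ L_0^\perp + [Y,L_0] : L_0^\perp \big] \asymp \delta (Y) .
\end{equation}
For an irreducible $G$-representation $\pi$, let $S(\pi) \subset \mf g$ be the union of the sets $\Omega + L^\perp$ for which $\tau_\Omega$ occurs in $\pi$. By \eqref{eq:dim},
\begin{equation}\label{eq:mu}
\mu_K (\pi)^2 \asymp \min \{ \delta (Y) : Y \in S(\pi) \} .
\end{equation}
For a lattice $\Lambda \subset L$ and $Y \in \mf g$, we consider the trace of a finite rank operator:
\[
m_\Lambda (\pi,Y) := \tr \Big( \vol (\Lambda)^{-1} \int_\Lambda \psi_Y (-Z) \, \pi (\exp Z) \, \mathrm{d} Z \Big) .
\]

\begin{lem}\label{lem:spectrum}
\enuma{
\item $m_\Lambda (\pi,Y) \neq 0$ if and only if $Y \in S(\pi) + \Lambda^\perp$.
\item $\Ad (g) S(\pi) \subset S(\pi) + \Ad (g) L^\perp$ for all $g \in G$.
}
\end{lem}
\begin{proof}
(a) By Theorem \ref{thm:orbit}, each copy of $\tau_\Omega$ in $\pi$ contributes $|\Omega|^{-1/2}$ times the number of elements of $\Omega$ in $Y + \Lambda^\perp$. These contributions are nonnegative.

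(b) Let $Y \in S(\pi)$ and $\Lambda = L \cap \Ad (g)^{-1} L$. By part (a) and the invariance of the trace, $m_{\Ad (g) \Lambda} (\pi, \Ad (g) Y) = m_\Lambda (\pi,Y) \neq 0$. Now apply part (a) again, noting that $(\Ad (g) \Lambda)^\perp = L^\perp + \Ad (g) L^\perp$.
\end{proof}

We will minimize a variant of $\delta$ over $S(\pi)$, in the spirit of the theory of minimal $K$-types \cite{MoPr}. Lemma \ref{lem:spectrum}(b) is only useful for bounded $g$. To pass to all $g \in G$, we need a coarse non-archimedean form of the convexity principle of Kempf and Ness \cite{KeNe}.

\begin{lem}\label{lem:KN}
Let $W$ be a finite-dimensional algebraic representation of $\mc G$ over $F$, with a norm. There are a compact set $C \subset G$ and a constant $c > 0$ with the following property. If $v \in W$ satisfies $\| g v \| \geq \| v \|$ for all $g \in C$, then $\| g v \| \geq c \| v \|$ for all $g \in G$.
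\end{lem}
\begin{proof}
Let $A \subset G$ be a maximal split torus. By the Cartan decomposition, $G = C_0 A C_0$ for a compact set $C_0 \ni 1$. Write $w = \sum_\lambda w_\lambda$ for the decomposition of $w \in W$ into $A$-weight vectors, and put $\| w \|' = \max_\lambda \| w_\lambda \|$. Choose $b \geq 1$ such that any two of the norms $w \mapsto \| k w \|$ and $w \mapsto \| k w \|'$, with $k \in C_0$, differ by at most a factor $b$.

Call a set $\Sigma$ of weights contractible if some $a \in A$ satisfies $|\lambda (a)| < 1$ for all $\lambda \in \Sigma$. For each of these finitely many sets, pick $a_\Sigma \in A$ with $|\lambda (a_\Sigma)| < b^{-2}$ for all $\lambda \in \Sigma$. Next pick $\epsilon \in (0,1)$ with $\epsilon |\lambda (a_\Sigma)| < b^{-2}$ for all contractible $\Sigma$ and all weights $\lambda$ of $W$. We take $C = \bigcup_\Sigma a_\Sigma C_0$ and $c = \epsilon b^{-2}$.

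Suppose that $\| g v \| < c \| v \|$, where $g = k_1 a k_2$ with $k_i \in C_0$ and $a \in A$. For $w = k_2 v$ we get $\| a w \|' < \epsilon \| w \|'$. Hence $\Sigma = \{ \lambda : \| w_\lambda \| \geq \epsilon \| w \|' \}$ is contractible. By construction $\| a_\Sigma w \|' < b^{-2} \| w \|'$, which gives $\| a_\Sigma k_2 v \| < \| v \|$.
\end{proof}

The next lemma is a converse to \eqref{eq:deltat}.

\begin{lem}\label{lem:normal}
Fix $c \geq 1$. There are a compact set $C' \subset G$ and a bounded set $B \subset \mf g$, such that every $Y \in \mf g$ with $\delta (Y) \leq c \, \Delta (Y)^2$ lies in $\Ad (C') (\mf t + B)$ for some $T \in \mf T$.
\end{lem}
\begin{proof}
Write $\mf g = \mf m \oplus \mf m'$, where both summands are $\ad Y$-stable and the eigenvalues have absolute value $\leq 1$ on $\mf m$ and $> 1$ on $\mf m'$. Then $Y \in \mf m$. Consider a Cartan subalgebra that contains the semisimple part $Y_s$. Over a splitting field, $\mf m$ is spanned by it and by the root spaces with $|\alpha (Y_s)| \leq 1$. These roots form a closed symmetric set, so $\mf m$ is a reductive subalgebra with orthogonal complement $\mf m'$. Moreover $\mf m$ is $G$-conjugate to a member $\mf m_0$ of a fixed finite list of subalgebras, each of which contains $\mf t$ for some $T \in \mf T$.

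Let $k = \dim \mf m'$. The operator $\wedge^k \ad Y$ acts on the line $\wedge^k \mf m'$ by a scalar $\lambda_0$ with $|\lambda_0| = \Delta (Y)^2$. Its other eigenvalues $\lambda_1, \ldots, \lambda_r$, listed with multiplicities, have strictly smaller absolute values. Hence the spectral projector
\[
P_{\mf m} = \prod\nolimits_{j=1}^r (\wedge^k \ad Y - \lambda_j) / (\lambda_0 - \lambda_j)
\]
has norm at most $c^r$. This is the projection onto $\wedge^k \mf m'$ defined by the decomposition $\mf g = \mf m \oplus \mf m'$. So it depends only on $\mf m$, in an equivariant way, and it determines $\mf m$.

The vector $P_{\mf m_0} \in \mathrm{End}(\wedge^k \mf g)$ is fixed by a maximal torus, so its $\mc G$-orbit is Zariski closed. (Its orbit under a suitable Borel subgroup is an orbit of a unipotent group, hence closed, and the flag variety is complete.) Since $F$ has characteristic zero, the orbit map is a submersion. Therefore all $G$-orbits in the $F$-points of that variety are open and closed, and every bounded subset of $G \cdot P_{\mf m_0}$ is covered by a compact subset of $G$. We conclude that $\mf m = \Ad (g) \mf m_0$ for some $g$ in a fixed compact set $C'$.

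Put $Y_0 = \Ad (g)^{-1} Y \in \mf m_0$. Restriction of $\wedge^{k+1} \ad Y_0$ to the fixed subspace $\mf m_0 \otimes \wedge^k \mf m_0'$ shows that
\[
\Delta (Y)^2 \, \big\| \ad Y_0 |_{\mf m_0} \big\| \ll \delta (Y_0) \ll \delta (Y) \leq c \, \Delta (Y)^2 .
\]
Thus the component of $Y_0$ in the semisimple algebra $[\mf m_0, \mf m_0]$ is bounded. Its component in the centre of $\mf m_0$ lies in $\mf t$.
\end{proof}

\begin{prop}\label{prop:param}
There is a lattice $\mf b \supset L^\perp$ with the following properties.
\enuma{
\item For every discrete series representation $\pi$ one can choose $T \in \mf T$ and $Y_\pi \in \mf t$ such that $Y_\pi \in S(\pi) + \mf b$ and $d(\pi) \asymp \Delta (Y_\pi)$.
\item The number of $\pi$ with $Y_\pi$ in a given coset of $\mf b$ is bounded independently of the coset.
}
\end{prop}
\begin{proof}
(a) Apply Lemma \ref{lem:KN} to $W = \bigoplus_k \mathrm{End}(\wedge^k \mf g)$, with the maximum of the operator norms. Having obtained $C$, we fix $\varepsilon \in F^\times$ such that $\varepsilon [\Ad (g) L^\perp, L] \subset L$ for all $g \in C$. Choose $Y \in S(\pi)$ for which the positive integer $\delta (\varepsilon Y)$ is minimal. By \eqref{eq:mu} and Proposition \ref{prop:degree}(b), $\delta (Y) \asymp d(\pi)^2$.

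For $g \in C$, Lemma \ref{lem:spectrum}(b) provides $Y' \in S(\pi)$ with $\Ad (g) Y - Y' \in \Ad (g) L^\perp$. Then
\[
\delta (\varepsilon \Ad (g) Y) = \delta (\varepsilon Y') \geq \delta (\varepsilon Y) .
\]
Lemma \ref{lem:KN} for the vector $(\wedge^k \ad (\varepsilon Y))_k$ now yields $\delta (Y) \ll \delta (\Ad (g) Y)$ for all $g \in G$. By the Jacobson--Morozov theorem in the centralizer of $Y_s$, the closure of $\Ad (G) Y$ contains $Y_s$. So it meets $\mf t$ for some $T \in \mf T$. As $\delta$ is locally constant, \eqref{eq:deltat} gives $\delta (Y) \ll \Delta (Y)^2$.

By Lemma \ref{lem:normal} there are $g \in C'$, $T \in \mf T$ and $Y_\pi \in \mf t$ with $\Ad (g)^{-1} Y \in Y_\pi + B$. Then
\[
\Delta (Y_\pi)^2 \asymp \delta (Y_\pi) \asymp \delta (Y) \asymp d(\pi)^2 .
\]
Let $\mf b$ be a lattice that contains $L^\perp$, $B$ and $\Ad (C')^{-1} L^\perp$. Lemma \ref{lem:spectrum}(b) shows that $Y_\pi \in S(\pi) + \mf b$.

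(b) If $Y_\pi \in Y + \mf b$, then $\pi$ contains $\tau_\Omega$ for one of the at most $[\mf b : L_0^\perp]$ orbits $\Omega$ that meet $Y + \mf b$. By \eqref{eq:dim} and part (a), $\dim \tau_\Omega \asymp \delta (Y_\pi)^{1/2} \asymp d(\pi)$. Proposition \ref{prop:degree}(a) allows only a bounded number of such $\pi$ for each $\Omega$.
\end{proof}

\section{Representations attached to very regular elements}

Fix $T \in \mf T$, with Galois splitting field $E$ and absolute root system $\Phi$. Let $\mf n$ be the orthogonal complement of $\mf t$ in $\mf g$. We write $Z = \sum_{i \in \Phi \cup \{0\}} Z_i$ for the weight decomposition of $Z \in \mf g \otimes_F E$, and $Z_{\mf n} = Z - Z_0$. In this section $\| \cdot \|$ is a $\mathrm{Gal}(E/F)$-invariant norm on $\mf g \otimes_F E$ such that
\[
\| Z \| = \max\nolimits_i \| Z_i \| \quad \text{and} \quad \| [Z,Z'] \| \leq \| Z \| \, \| Z' \| .
\]
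If $T$ is elliptic, its normalizer in $G$ is compact, and we require that it preserves the norm. Such a norm is obtained by taking a maximum over translates and rescaling.

Let $R \geq 1$ and let $Y \in \mf t$ be \emph{$R$-regular}, by which we mean that $|\alpha (Y)| \geq R$ for all $\alpha \in \Phi$. Throughout this section, implied constants are independent of $R$ and $Y$. All statements are made for $R$ larger than a bound which is independent of $Y$. Put $a_0 = R$ and $a_\alpha = |\alpha (Y)|$, and define norms
\[
\nu (Z) = \max\nolimits_i a_i^{1/2} \| Z_i \| , \qquad \nu^* (Z) = \max\nolimits_i a_i^{-1/2} \| Z_i \| .
\]
If $i, j, i+j \in \Phi \cup \{0\}$, then each of $a_i, a_j, a_{i+j}$ is at most the maximum of the other two, so at most $R^{-1}$ times their product. It follows that
\begin{equation}\label{eq:brackets}
\nu ([Z,Z']) \leq R^{-1/2} \nu (Z) \nu (Z') , \qquad \nu^* ([Z,Z']) \leq R^{-1/2} \nu (Z) \nu^* (Z') .
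\end{equation}
We also note that $\nu^* ([Z,Y]) = \nu (Z)$ for $Z \in \mf n$.

The symplectic form $\omega (Z,Z') = \langle Y, [Z,Z'] \rangle$ on $\mf n$ satisfies $|\omega (Z,Z')| \ll \nu (Z) \nu (Z')$. Conversely, for every $Z \in \mf n$ there is a nonzero $Z' \in \mf n$ with $|\omega (Z,Z')| \gg \nu (Z) \nu (Z')$. Indeed, over $E$ a suitable root vector $Z''$ has this property. Since $\nu$ is Galois invariant, we can then take $Z' = \mathrm{Tr}_{E/F} (x Z'')$, for a suitable $x$ in a fixed $\mf o_F$-basis of $\mf o_E$. For $b > 0$ we define the lattices
\begin{align*}
\mf t_1 & = \{ Z \in \mf t : \nu (Z) \leq b \} , & \mf t_1^* & = \{ A \in \mf t : \psi_A |_{\mf t_1} = 1 \} , \\
M & = \{ Z \in \mf n : \nu (Z) \leq b \} , & M^\sharp & = \{ Z \in \mf n : \psi (\omega (Z,M)) = 1 \} .
\end{align*}
By the above, $\nu \ll b^{-1}$ on $M^\sharp$. We fix $b$, independently of $R$ and $Y$, such that $M^\sharp \subset 2 M$. Notice that $\mf t_1$ and $\mf t_1^*$ do not depend on $Y$. We put
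\[
\mf j = \mf t_1 \oplus M , \qquad \mf j_+ = \mf t_1 \oplus M^\sharp , \qquad \text{so that} \quad \mf j_+^\perp = \mf t_1^* \oplus [M,Y] .
\]
The lattices $\mf j$ and $\mf j_+$ lie between two $\nu$-balls of fixed radii in $\mf g$, and $\mf j_+^\perp$ lies between two $\nu^*$-balls of fixed radii. Hence \eqref{eq:brackets} and the inequalities $a_i \geq R$ give
\begin{equation}\label{eq:small}
[\mf j, \mf j] \subset p^3 \mf j_+ , \qquad \mf j \subset L , \qquad \mf b \subset \mf j_+^\perp , \qquad \| A \| \ll R^{1/2} \text{ for } A \in \mf t_1^* .
\end{equation}

The term of degree $n$ in the Campbell--Hausdorff series is $p^{1-n}$ times a $\Z_p$-linear combination of iterated brackets \cite[Ch.~II, \S 8]{Bou}. By \eqref{eq:small}, for $n \geq 3$ its values on $\mf j$ lie in $p^{3(n-2) + 1 - n} [\mf j, \mf j_+]$. Thus
\begin{equation}\label{eq:BCH}
\log (\exp Z \exp Z') \in Z + Z' + \tfrac12 [Z,Z'] + [\mf j, \mf j_+] \qquad \text{for } Z, Z' \in \mf j .
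\end{equation}
In particular $J = \exp \mf j$ and $J_+ = \exp \mf j_+$ are open subgroups of $K$. We define $\rho_Y = \psi_Y \circ \log$, as a function on $J_+$.

\begin{lem}\label{lem:Heis}
\enuma{
\item $\rho_Y$ is a character, and $J$ normalizes $(J_+,\rho_Y)$. There is a unique $\eta \in \mathrm{Irr}(J)$ that contains $\rho_Y$. It has dimension $[M : M^\sharp]^{1/2}$ and its trace vanishes outside $J_+$.
\item If $T$ is elliptic, then $T$ normalizes $J$ and $(J_+,\rho_Y)$, and $\eta$ extends to $T J$.
}
\end{lem}
\begin{proof}
(a) Consider the Heisenberg group $\mf n \times \C^\times$, with product
\[
(Z,z) (Z',z') = \big( Z + Z', z z' \psi (\tfrac12 \omega (Z,Z')) \big) .
\]
As $M^\sharp \subset 2 M$, the set $M^\sharp \times \{1\}$ is a central subgroup of $M \times \C^\times$. Let $Q$ be the quotient, and define
\[
\phi : J \to Q , \qquad \exp Z \mapsto (Z_{\mf n}, \psi_Y (Z)) .
\]
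We have $\langle Y, [Z,Z'] \rangle = \omega (Z_{\mf n}, Z'_{\mf n})$, so $\psi_Y$ is trivial on $[\mf j, \mf j_+]$. The last two summands in \eqref{eq:BCH} lie in $2 \mf j_+$, and for $Z \in M$, $Z' \in 2 M^\sharp$ we have $(Z + Z', z) = (Z,z) (Z',1)$. Hence $\phi$ is a group homomorphism. The preimage of the central subgroup $\C^\times$ is $J_+$, and $\phi |_{J_+} = \rho_Y$. Further $J / J_+ \cong M / M^\sharp$, and the commutator pairing on this group is the nondegenerate pairing $\psi \circ \omega$. The claims now follow from the Stone--von Neumann theorem for finite groups.

(b) The compact group $T$ fixes $Y$ and preserves $\nu$. So it stabilizes all our lattices, it acts on $\mf n$ through $Sp (\mf n, \omega)$, and $\phi$ is $T$-equivariant. Let $\mc S$ be the irreducible smooth representation of $\mf n \times \C^\times$ on which $\C^\times$ acts by scalar multiplication. In a lattice model one sees that the space of $M^\sharp \times \{1\}$-invariants in $\mc S$ has dimension $[M : M^\sharp]^{1/2}$. Via $\phi$, this space realizes $\eta$.

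The projective Weil representation of $Sp (\mf n,\omega)$ on $\mc S$ provides operators $w(t)$ on this space, such that $w(t) \eta (k) w(t)^{-1} = \eta (t k t^{-1})$ for $t \in T$ and $k \in J$. Commuting elements of a symplectic group have commuting lifts to the metaplectic group \cite[Ch.~2, II.5]{MVW}, so the $w(t)$ commute. Thus $\{ (t, z w(t)) : t \in T, z \in \C^\times \}$ is an abelian extension of $T$ by $\C^\times$. By Schur's lemma, $t \mapsto (t,\eta (t))$ splits it over $T \cap J$. As $\C^\times$ is divisible, this splitting extends to $T$. That yields an extension of $\eta$ to $T J$.
\end{proof}

\begin{lem}\label{lem:Hensel}
\enuma{
\item The map $(Z,A) \mapsto \Ad (\exp Z) (Y + A)$ is a bijection from $M \times \mf t_1^*$ to $Y + \mf j_+^\perp$.
\item Let $\mf u \subset \mf n$ be an $\ad \mf t$-stable Lie subalgebra of $\mf g$. The same map sends $(M \cap \mf u) \times \{0\}$ onto $Y + (\mf j_+^\perp \cap \mf u)$.
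}
\end{lem}
\begin{proof}
Identify $(Z,A)$ with $x = A + [Z,Y] \in \mf j_+^\perp$, so that $\nu^* (x) = \max (\nu (Z), \nu^* (A))$. Our map becomes $x \mapsto Y + x + f(x)$, where
\[
f(x) = \sum\nolimits_{n \geq 1} (\ad Z)^n \Big( \frac{A}{n!} + \frac{[Z,Y]}{(n+1)!} \Big) .
\]
We have $f(0) = 0$. By \eqref{eq:brackets} and the bound $|(n+1)!| \geq |p|^n$, the map $f$ is Lipschitz for $\nu^*$ with a constant $\ll R^{-1/2}$. Hence it is a contraction from $\mf j_+^\perp$ to itself, and $x \mapsto x + f(x)$ is a bijection of $\mf j_+^\perp$. For part (b), we apply the same argument to the $f$-stable closed subgroup $[M \cap \mf u, Y] = \mf j_+^\perp \cap \mf u$.
\end{proof}

Let $Y' \in \mf t'$ be another $R$-regular element, with $T' \in \mf T$. We mark the associated objects with a prime. Recall that $g \in G$ intertwines $\rho_{Y'}$ with $\rho_Y$ if $\rho_Y (k) = \rho_{Y'} (g^{-1} k g)$ for all $k \in J_+ \cap g J'_+ g^{-1}$.

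\begin{lem}\label{lem:intertwining}
\enuma{
\item Suppose that $g$ intertwines $\rho_{Y'}$ with $\rho_Y$. Then $T' = T$ and $g \in J n J'$, for an element $n$ that normalizes $T$ and such that $\Ad (n) (Y' + \mf t_1^*)$ meets $Y + \mf t_1^*$.
\item If $n$ normalizes $T$ and $\Ad (n) (Y + \mf t_1^*)$ meets $Y + \mf t_1^*$, then $n \in T$. Consequently every element that intertwines $\rho_Y$ with itself lies in $J T J$.
}
\end{lem}
\begin{proof}
(a) The characters $\psi_Y$ and $\psi_{\Ad (g) Y'}$ agree on $\mf j_+ \cap \Ad (g) \mf j'_+$. Therefore $Y + \mf j_+^\perp$ meets $\Ad (g) (Y' + (\mf j'_+)^\perp)$. By Lemma \ref{lem:Hensel}(a), some $n \in J g J'$ conjugates an element of $Y' + (\mf t'_1)^*$ to an element of $Y + \mf t_1^*$. By \eqref{eq:small} these two elements are regular, so $n T' n^{-1} = T$. Hence $T' = T$.

(b) Let $w$ be the image of $n$ in the Weyl group of $\Phi$. By \eqref{eq:small}, $\| w Y - Y \| \ll R^{1/2}$. If $w \neq 1$, its fixed space lies in the kernel of some root $\alpha$, so $\alpha$ factors through $w - 1$. Then $R \leq |\alpha (Y)| \ll R^{1/2}$, which is impossible for large $R$.
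\end{proof}

Let $\Pi_Y$ be the set of irreducible $G$-representations that contain $\rho_Y$.

\begin{prop}\label{prop:elliptic}
Suppose that $T$ is elliptic.
\enuma{
\item $\Pi_Y$ has $\vol (T) \vol (\mf t_1^*)$ elements. They are supercuspidal, with formal degree $|D(Y)|^{1/2} / \vol (T)$.
\item The $R$-regular elements of $\mf t$ form a union of cosets of $\mf t_1^*$. The function $|D|$ is constant on each of these cosets, and $W_T$ permutes them freely.
\item $\Pi_{Y'} = \Pi_Y$ if $T' = T$ and $Y' \in W_T Y + \mf t_1^*$. Otherwise $\Pi_{Y'}$ and $\Pi_Y$ are disjoint.
}
\end{prop}
\begin{proof}
(a) By Lemma \ref{lem:Heis}, the irreducible representations $\sigma$ of $T J$ that contain $\rho_Y$ are the twists of one extension of $\eta$ by the characters of $T J / J \cong T / \exp \mf t_1$. Their number is $\vol (T) / \vol (\mf t_1) = \vol (T) \vol (\mf t_1^*)$, and they are $\rho_Y$-isotypic on $J_+$. By Lemma \ref{lem:intertwining}(b), only elements of $T J$ can intertwine two of them. Hence the compactly induced representations $\mathrm{ind}_{TJ}^G \sigma$ are irreducible, supercuspidal and pairwise inequivalent, see \cite[\S 11.4]{BuHe}. By Frobenius reciprocity they exhaust $\Pi_Y$.

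The formal degree of $\mathrm{ind}_{TJ}^G \sigma$ is $\dim (\sigma) / \vol (TJ)$. Give $\mf n$ the self-dual measure for $\psi \circ \langle \, , \rangle$. Then $\vol (TJ) = \vol (T) \vol (M)$. The lattice $M^\sharp$ is dual to $[M,Y]$, which has volume $|D(Y)| \vol (M)$. So $\dim (\sigma)^2 = [M : M^\sharp] = |D(Y)| \vol (M)^2$, as required.

(b) For $A \in \mf t_1^*$ we have $|\alpha (A)| < R$ by \eqref{eq:small}, so $|\alpha (Y + A)| = |\alpha (Y)|$. The group $W_T$ stabilizes $\mf t_1^*$, and it acts freely by Lemma \ref{lem:intertwining}(b).

(c) Replacing $Y$ by $Y + A$, with $A \in \mf t_1^*$, does not change $\nu$ or $M$. By \eqref{eq:brackets} it does not change $[M,Y]$ either, so $\rho_{Y+A} = \rho_Y$. The whole construction is equivariant for the normalizer of $T$, which proves the first claim. If an irreducible representation contains both $\rho_Y$ and $\rho_{Y'}$, then some element of $G$ intertwines them, and Lemma \ref{lem:intertwining}(a) applies.
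\end{proof}

Non-elliptic Cartan subalgebras contain as many $R$-regular elements as elliptic ones, so we must show that they do not contribute.

\begin{prop}\label{prop:nonelliptic}
If $T$ is not elliptic, then $\Pi_Y$ contains no discrete series representation.
\end{prop}
\begin{proof}
There is a proper parabolic subgroup of $G$ that contains $T$. Let $U$ be its unipotent radical, with Lie algebra $\mf u \subset \mf n$. We claim that
\begin{equation}\label{eq:U}
U \cap J T J = U \cap J = \exp (M \cap \mf u) .
\end{equation}
Let $u = k_1 t k_2 \in U$, with $k_i \in J$ and $t \in T$. Then $t k$ is unipotent for $k = k_2 k_1$, so its powers form a bounded set. We use operator norms with respect to $\nu$. By \eqref{eq:brackets}, $\| \Ad (k) - 1 \| < 1$. With $a = \max_\alpha |\alpha (t)| \geq 1$, it follows that
\[
\| \Ad (t k)^n - \Ad (t)^n \| < a^n = \| \Ad (t)^n \| \qquad \text{for all } n \geq 1 .
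\]
Hence $a = 1$, which means that $|\alpha (t)| = 1$ for all $\alpha \in \Phi$. So $t$ stabilizes $Y + \mf j_+^\perp$, and by Lemma \ref{lem:Heis}(a) the same goes for $J$. Therefore $\Ad (u) Y \in Y + (\mf j_+^\perp \cap \mf u)$. By Lemma \ref{lem:Hensel}(b), $\Ad (u) Y = \Ad (\exp Z) Y$ for some $Z \in M \cap \mf u$. The centralizer of $Y$ in $U$ is trivial, so $u = \exp Z$. This proves \eqref{eq:U}.

Since $\psi_Y$ is trivial on $\mf n$, the character $\rho_Y$ is trivial on $U \cap J_+$. The trace of $\eta$ vanishes outside $J_+$, so $\eta$ has a nonzero $U \cap J$-fixed vector. Suppose now that a discrete series representation $\pi$ contains $\rho_Y$. Then it contains $\eta$, and we let $v$ be such a vector, of length one. The matrix coefficient $g \mapsto (\pi (g) v, v)$ vanishes unless $g$ intertwines $\rho_Y$ with itself. By Lemma \ref{lem:intertwining}(b) and \eqref{eq:U},
\[
\int_U (\pi (u) v, v) \, \mathrm{d} u = \vol_U (U \cap J) \neq 0 .
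\]
This contradicts Harish-Chandra's theorem that smooth matrix coefficients of discrete series representations are cusp forms: their integrals over unipotent radicals of proper parabolic subgroups converge absolutely and vanish \cite[\S 4.4]{Sil}.
\end{proof}

\section{Counting discrete series representations}

We fix $R$ so large that the previous section applies to all $T \in \mf T$. It remains to estimate the part of $\mf t$ that is not $R$-regular. This is the only place where we use that $\Phi$ is irreducible. The archimedean counterpart of this estimate is the main point in the proof of \cite[Theorem 5.1]{LaLu}. Recall that $\theta = \frac{2 (\ell - 1)}{h (\ell - 1) + 1}$.

\begin{lem}\label{lem:volume}
Fix $T \in \mf T$ and $R' > 0$. For $X \geq 2$,
\[
\vol \big\{ Y \in \mf t : |D(Y)| \leq X^2 , \ \min\nolimits_{\alpha \in \Phi} |\alpha (Y)| \leq R' \big\} \ll X^\theta (\log X)^{\ell - 1} .
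\]
\end{lem}
\begin{proof}
We may ignore the null set where $D(Y) = 0$. Given $Y$, choose roots $\alpha_1, \ldots, \alpha_\ell$ successively, such that $x_j = |\alpha_j (Y)|$ is minimal among the roots outside the span of $\alpha_1, \ldots, \alpha_{j-1}$. Then $x_1 \leq \cdots \leq x_\ell$, and these numbers lie in the discrete group $|E^\times|$. Put $y = x_1 \cdots x_\ell$.

Let $n_j$ be the number of roots in the span of $\alpha_1, \ldots, \alpha_j$, so that $n_0 = 0$ and $n_\ell = \ell h$. For $j < \ell$ these roots form a proper parabolic subsystem. The Coxeter number of an irreducible root system is one more than the height of its highest root, so all components of that subsystem have Coxeter number at most $h - 1$. Hence $n_j \leq j (h-1)$ for $j < \ell$, and
\begin{equation}\label{eq:D}
X^2 \geq |D(Y)| \geq \prod_{j=1}^\ell x_j^{n_j - n_{j-1}} = x_\ell^{\ell h} \prod_{j=1}^{\ell - 1} \Big( \frac{x_j}{x_{j+1}} \Big)^{n_j} \geq x_\ell^\ell \, y^{h-1} .
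\end{equation}
From $x_1 \leq R'$ we get $y \leq R' x_\ell^{\ell - 1}$. Together with \eqref{eq:D} this gives $y^\ell \ll (X^2 y^{1-h})^{\ell - 1}$, that is, $y \ll X^\theta$. Moreover, \eqref{eq:D} and $x_1 \geq y \, x_\ell^{1 - \ell}$ imply $|\log x_j| \ll \log X + |\log y|$ for all $j$. So for each value of $y$ there are $\ll (\log X + |\log y|)^{\ell - 1}$ possibilities for the data $(\alpha_j, x_j)_j$.

All $Y$ with given data lie in the lattice $\{ Y \in \mf t : |\alpha_j (Y)| \leq x_j \text{ for all } j \}$. If $Y_1, \ldots, Y_\ell$ is a basis of this lattice, then its volume is $\asymp |\det (\alpha_j (Y_i))| \leq y$. Hence the volume in the statement is
\[
\ll \sum\nolimits_{y \in |E^\times| ,\; y \ll X^\theta} \; y \, (\log X + |\log y|)^{\ell - 1} \ll X^\theta (\log X)^{\ell - 1} . \qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
Let $\mc G$ be a connected, absolutely almost simple group over a finite extension of $\Q_p$, and define $V_G$ by \eqref{eq:V}.
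\enuma{
\item $V_G (q^{\ell h / 2} X) = q^\ell \, V_G (X)$ and $V_G (X) \asymp X^{2/h}$, for all $X > 0$.
\item $N_G (X) = V_G (X) + O \big( X^\theta (\log X)^{\ell - 1} \big)$ for $X \geq 2$. The same formula holds if one counts only supercuspidal representations.
\item The series $\sum_\pi d(\pi)^{-s}$, over all discrete series representations of $G$, has abscissa of convergence $2/h$. It extends meromorphically to $\mathrm{Re}(s) > \theta$. In that region all its poles are simple and lie in $\frac{2}{h} + \frac{4 \pi i}{\ell h \log q} \Z$, and $2/h$ is one of them.
}
\end{thm}
\begin{proof}
(a) The $R$-regular elements of $\mf t$ with bounded $|D(Y)|$ form a bounded set, so $V_G (X)$ is finite by Lemma \ref{lem:volume}. It is positive because elliptic maximal tori exist. The functional equation holds since $D$ is homogeneous of degree $\ell h$ on the $\ell$-dimensional space $\mf t$. As $V_G$ is nondecreasing, it follows that $V_G (X) \asymp X^{2/h}$.

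(b) Call $\pi$ regular if it belongs to $\Pi_Y$ for some elliptic $T \in \mf T$ and some $R$-regular $Y \in \mf t$. By Proposition \ref{prop:elliptic} such $\pi$ are supercuspidal, and the number of them with $d(\pi) \leq X$ is exactly
\[
\sum_{T \in \mf T \text{ elliptic}} \frac{\vol (T)}{|W_T|} \, \vol \big\{ Y \in \mf t : Y \text{ is $R$-regular}, \ |D(Y)|^{1/2} \leq X \vol (T) \big\} .
\]
By Lemma \ref{lem:volume}, this equals $V_G (X) + O (X^\theta (\log X)^{\ell - 1})$.

Let $\pi$ be any other discrete series representation with $d(\pi) \leq X$, and take $T$ and $Y_\pi \in \mf t$ from Proposition \ref{prop:param}. Suppose that $Y = Y_\pi$ is $R$-regular. By \eqref{eq:small} we have $Y \in S(\pi) + \mf j_+^\perp$, so $m_{\mf j_+} (\pi, Y) \neq 0$ by Lemma \ref{lem:spectrum}(a). This number is the multiplicity of $\rho_Y$ in $\pi$, so $\pi \in \Pi_Y$. By Proposition \ref{prop:nonelliptic} the torus $T$ is elliptic. Then $\pi$ is regular, contrary to our assumption.

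Hence $\min_\alpha |\alpha (Y_\pi)| < R$, while $\Delta (Y_\pi) \asymp d(\pi) \leq X$. Every $Y \in Y_\pi + (\mf t \cap \mf b)$ therefore satisfies
\[
\min\nolimits_\alpha |\alpha (Y)| \ll 1 \quad \text{and} \quad |D(Y)| \leq \Delta (Y)^2 \ll X^2 .
\]
By Lemma \ref{lem:volume} there are $O (X^\theta (\log X)^{\ell - 1})$ such cosets of $\mf t \cap \mf b$. By Proposition \ref{prop:param}(b), each of them accounts for a bounded number of representations.

(c) The abscissa is $2/h$ by parts (a) and (b). By Proposition \ref{prop:degree}(b), $N_G$ vanishes near $0$. For $\mathrm{Re}(s) > 2/h$, partial summation and the functional equation of $V_G$ give
\begin{align*}
\sum\nolimits_\pi d(\pi)^{-s} & = s \int_0^\infty N_G (X) X^{-s-1} \, \mathrm{d} X \\
& = \frac{s}{1 - q^{\ell - s \ell h / 2}} \int_1^{q^{\ell h / 2}} V_G (X) X^{-s-1} \, \mathrm{d} X + H(s) .
\end{align*}
By part (b), $H$ is holomorphic for $\mathrm{Re}(s) > \theta$. The last integral is an entire function of $s$, and it is positive at $s = 2/h$.
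\end{proof}

\end{document}
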